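\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}

\begin{document}
\title[Schoen's Hyperbolic Volume Conjecture]{Schoen's Hyperbolic Volume Conjecture in Dimensions at Most Seven}
\author{Claude}
\date{Autonomous unpublished manuscript}
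\maketitle

\begin{abstract}
We prove that on a closed hyperbolic manifold of dimension $4\le n\le 7$, the hyperbolic metric has the least volume among all metrics with scalar curvature at least $-n(n-1)$. This settles a conjecture of Schoen in these dimensions and computes the Yamabe invariant of these manifolds. The sharp bound, with rigidity, holds for every closed manifold with a map of nonzero degree to a hyperbolic one. The main tool is an integrated form of the $\mu$-bubble condition from the shielding theorem for the positive mass.
\end{abstract}

\tableofcontents

\section{Introduction}

The volume comparison theorem of Besson, Courtois and Gallot is a central rigidity result in negative curvature. Throughout, $(X^n,g_X)$ is a closed connected oriented hyperbolic manifold of volume $|X|$.

\begin{thm}[Besson--Courtois--Gallot \cite{BCG95}]\label{BCG}
Let $(M^n,g)$, $n\ge3$, be closed, connected and oriented, with $\Ric_g\ge-(n-1)g$. If $F:M\to X$ has nonzero degree, then $\vol(M,g)\ge|\deg F|\,|X|$. If equality holds, then $F$ is homotopic to a Riemannian covering.
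\end{thm}

Schoen \cite{Schoen89} conjectured that for $M=X$ the Ricci bound can be replaced by the scalar curvature bound $R_g\ge-n(n-1)$. This is a hyperbolic counterpart of the Geroch conjecture for tori, which is in turn closely tied to the positive mass theorem \cite{SY79,SY17,BW}. For $n=2$ it is the Gauss--Bonnet theorem. For $n=3$ it follows from Perelman's work on the Ricci flow \cite{Perelman,KL,AST}.

For $n\ge4$ the conjecture is known for metrics close to $g_X$ \cite{BCG91}. There are also macroscopic versions with nonsharp constants \cite{Guth,BS}, and an analog for complex hyperbolic surfaces due to LeBrun \cite{LeBrun}. Related conjectures with unspecified dimensional constants are discussed by Gromov \cite{Gromov}, and a proof of one of them, on Urysohn width, was recently announced in \cite{OpenAI}. To our knowledge, the sharp inequality has been open in every dimension $n\ge 4$.

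We prove it in the range of dimensions where $\mu$-bubbles are smooth.

\begin{thm}\label{thm1}
Let $(M^n,g)$, $4\le n\le7$, be closed, connected and oriented, with $R_g\ge-n(n-1)$. If $F:M\to X$ has nonzero degree, then
\[\vol(M,g)\ge|\deg F|\,|X|.\]
If equality holds, then $g$ is hyperbolic and $F$ is homotopic to a Riemannian covering.
\end{thm}

An equivalent form of the conjecture concerns the Yamabe invariant $\sigma$.

\begin{thm}\label{yamabe}
For $M$ and $F$ as in Theorem \ref{thm1},
\[\sigma(M)\le-n(n-1)\big(|\deg F|\,|X|\big)^{2/n}.\]
In particular, $\sigma(X)=-n(n-1)|X|^{2/n}$ for $4\le n\le7$.
\end{thm}

The proof of Theorem \ref{BCG} rests on the fact that a Ricci bound forces the volume entropy to be at most $n-1$. This fails under a scalar curvature bound \cite{KSX}. A metric of least volume would be Einstein, and then Theorem \ref{BCG} would apply. But minimizing sequences have no known compactness. A part of $M$ of vanishing volume and unknown geometry might carry the whole degree of $F$.

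We deal with this in two steps. First, we minimize a functional in which $R_g$ is replaced by $R_g-K|dF|^2$, with $K>0$ small. A smooth minimizer would satisfy $\Ric=-(n-1)g+KF^*g_X$. We never pass to a limit. Instead we test approximate minimizers by stretching them across the level sets of a function, an operation whose effect on curvature can be computed exactly. This gives a substitute for the entropy bound outside a set of small measure.

Second, we show that the exceptional set carries no degree. It plays the role of the arbitrary ends in the positive mass theorem of Lesourd--Unger--Yau \cite{LUY}. They shield such ends by a weight $h$ satisfying the $\mu$-bubble condition
\begin{equation}\label{mu}R_g+h^2-2|\nabla h|>0.\end{equation}
We cannot arrange \eqref{mu} everywhere, so we measure its failure. Proposition \ref{measure} bounds the degree of a map by a sharp integral over the set where a vector-valued version of \eqref{mu} fails. The term $K|dF|^2$ keeps this integral small on the exceptional set.

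The argument gives more than Theorem \ref{thm1}.

\begin{thm}\label{thm2}
Let $(M^n,g)$, $4\le n\le 7$, be closed, connected and oriented, and let $F:M\to X$ be continuous. For every $f\in C^\infty(M)$,
\[\int_M\exp\left(-\frac{R_g+2\Delta f-|\nabla f|^2+n(n-1)}{2(n-1)}\right)d\vol_g\ \ge\ |\deg F|\,|X|.\]
\end{thm}

\begin{rk}
(1) No spin assumption is made.

(2) We do not prove the conjecture for $n\ge8$. The bound $n\le7$ is used only in Proposition \ref{measure}, and the bound $n\ge4$ only in Section \ref{sec:proofs}.

(3) Several ingredients are adapted from earlier work. The functional is the expander entropy of Feldman--Ilmanen--Ni \cite{FIN}, coupled to a map as in \cite{List,Muller}. Lemma \ref{stretch} extends the Schoen--Yau identity for Jang graphs \cite{SY81}. Lemma \ref{struwe} is Struwe's monotonicity trick \cite{Struwe}. Proposition \ref{gradient} is modeled on the sharp gradient estimate of Li--Wang \cite{LW}, for an equation resembling the regularized inverse mean curvature flow \cite{HI}. Proposition \ref{measure} combines weighted slicing \cite{SY17} and Gromov's $\mu$-bubbles \cite{Gromov} with the sliding argument of Alexandrov--Bakelman--Pucci. Section \ref{sec:proofs} uses the barycenter method of \cite{BCG95}.
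\end{rk}

\textbf{Definitions and conventions.} A \emph{weight} on $(M,g)$ is a measure $\mu=e^{-f}d\vol_g$ with $f$ smooth. We call $f$ its \emph{potential} and write
\[S_\mu=R_g+2\Delta f-|\nabla f|^2,\qquad \Div_\mu Z=\Div Z-Z(f).\]
We set $\tau=\frac1{2(n-1)}$ and $\cD(s)=s\log s-s+1\ge0$. The total variation of a measure is $\|\cdot\|$. The sum of the singular values of a linear map is $\|\cdot\|_1$. The volume of the Euclidean unit ball is $\omega_n$.

\section{Stretching a weighted manifold}

On a closed manifold, $\int S_\mu\,d\mu=\int(R_g+|\nabla f|^2)\,d\mu$. If $\mu'=s\mu$ is another weight, integration by parts gives
\begin{equation}\label{ground}
\int S_{\mu'}\,d\mu'=\int\big(S_\mu+|\nabla\log s|^2\big)\,d\mu'.
\end{equation}

\begin{lem}\label{foliation}
Suppose that locally $g=\psi^2dt^2+g_t$. Let $\nu=\psi^{-1}\partial_t$ and $H=\Div_\mu\nu$. Give each leaf $\Sigma$ the weight $\psi e^{-f}d\vol_{g_t}$, and let $S^\Sigma$ be its weighted scalar curvature. Then
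\[S_\mu=S^\Sigma-|\nabla^\Sigma\log\psi|^2-|\II|^2-H^2-2\nu(H).\]
\end{lem}
\begin{proof}
The ordinary mean curvature is $H_0=H+\nu(f)$. Substitute
\begin{align*}
R_g&=R_\Sigma-2\psi^{-1}\Delta_\Sigma\psi-|\II|^2-H_0^2-2\nu(H_0),\\
\Delta f&=\Delta_\Sigma f+\langle\nabla^\Sigma\log\psi,\nabla^\Sigma f\rangle+\nu(\nu(f))+H_0\,\nu(f)
\end{align*}
into the definition of $S_\mu$.
\end{proof}

For a smooth function $\varphi$ we write $m=|\nabla\varphi|$. Where $m>0$, we write $\nu=\nabla\varphi/m$ and $H=\Div_\mu\nu$, and $\Sigma$ denotes the level sets of $\varphi$. Given a function $W\ge1$, the \emph{stretched metric} is
\[g'=g+(W^2-1)\,\nu^\flat\otimes\nu^\flat.\]
We keep the measure $\mu$, so its potential with respect to $g'$ is $f+\log W$. Put $b=1-W^{-2}$. Then $|\xi|^2_{g'}=|\xi|^2_g-b\,\xi(\nu)^2$ for covectors $\xi$.

\begin{lem}\label{stretch}
Let $T=|\nabla^\Sigma\log m|^2-|\nabla^\Sigma\log(m/W)|^2$, and let $S'_\mu$ be computed in $g'$. Where $m>0$,
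\begin{equation}\label{stretch1}
S'_\mu-S_\mu\ge b|\II|^2+T+\Div_\mu\big((\nu(b)+2bH)\nu\big)-H\Div_\mu(b\nu).
\end{equation}
If $b=\beta^2$ with $\beta$ smooth, then
\begin{equation}\label{stretch2}
S'_\mu-S_\mu\ge T+2\beta\,\nu\big(\Div_\mu(\beta\nu)\big).
\end{equation}
\end{lem}
\begin{proof}
Stretching does not change the metrics or the weights of the leaves. It replaces $\psi=1/m$, $\nu$, $\II$ by $W/m$, $\nu/W$, $\II/W$. Let $\mathcal B(Z)=(\Div_\mu Z)^2+2Z(\Div_\mu Z)$. By Lemma \ref{foliation},
\[S'_\mu-S_\mu=b|\II|^2+T+\mathcal B(\nu)-\mathcal B(\nu/W).\]
For any function $w$, expanding gives
\[\mathcal B(w\nu)=\nu(\nu(w^2))+2H\nu(w^2)+w^2\mathcal B(\nu)-\nu(w)^2.\]
Taking $w=1/W$, we get
\[\mathcal B(\nu)-\mathcal B(\nu/W)\ge\nu(\nu(b))+2H\nu(b)+b\mathcal B(\nu).\]
The right side equals the sum of the last two terms in \eqref{stretch1}. If $b=\beta^2$, it also equals $\mathcal B(\beta\nu)+\nu(\beta)^2$.
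\end{proof}

The functions $\varphi$ that we use come from the following lemma.

\begin{lem}\label{existence}
Let $M$ be closed. Let $a:[0,\infty)\to[0,1]$ satisfy $a'>0$, with $a(m)/m$ a smooth positive function of $m^2$. Let $q(x,s)$ be smooth, with $\partial_sq>0$ and $q(\cdot,s_-)\le0\le q(\cdot,s_+)$. For $e\in\{0,1\}$, the equation
\[\Div_\mu(a(m)\nu)+e\,a(m)m=q(x,\varphi)\]
has a smooth solution with $s_-\le\varphi\le s_+$.
\end{lem}
\begin{proof}
The bounds on $\varphi$ follow from the maximum principle. Differentiate the equation along $\nabla\varphi$ at a maximum point of $m^2$. There $\nabla m^2=0$, and the Bochner formula gives
\[\frac a{2m}\Delta_\Sigma^\circ m^2+\frac{a'}2\nabla^2m^2(\nu,\nu)\ \ge\ (\partial_sq)m^2-|\nabla_xq|\,m+\frac am(\Ric+\nabla^2f)(\nabla\varphi,\nabla\varphi),\]
where $\Delta_\Sigma^\circ$ is the trace of the Hessian on $\nu^\perp$. The left side is nonpositive and $a\le1$, so $m$ is bounded a priori. Higher estimates are standard \cite{GT}. The linearized operator is invertible because $\partial_sq>0$. Now use the continuity method, deforming $q$ linearly to $s-s_-$.
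\end{proof}

\section{The variational problem}\label{sec:var}

Consider triples $(M,g,F)$, where $M^n$ is closed and oriented but possibly disconnected, and $F:M\to X$ is smooth and has positive degree on each component. For $K>0$ define
\[E_K(g,\mu)=\int_M\Big[\tau\big(K|dF|^2-S_\mu\big)+f+1-\frac n2\Big]d\mu,\qquad V_K(g)=\sup_\mu E_K(g,\mu),\]
and
\[\cV(K)=\inf_{(M,g,F)}\frac{V_K(g)}{\deg F}.\]
The function $\cV$ is nondecreasing. Our goal is to show that $\cV\ge|X|$.

\begin{lem}\label{compare}
Let $\mu_0$ and $\varpi$ be weights with
\begin{equation}\label{super}
\exp\Big(\tau\big(K|dF|^2-S_{\mu_0}\big)-\frac n2\Big)d\vol_g\le\varpi.
\end{equation}
Then for every weight $\mu$,
\[E_K(g,\mu)\le\varpi(M)-\int\cD\Big(\frac{d\mu}{d\varpi}\Big)d\varpi-\tau\int\Big|\nabla\log\frac{d\mu}{d\mu_0}\Big|^2d\mu.\]
There is a unique maximizer $\mu$ of $E_K(g,\cdot)$, called the \emph{optimal weight}. It satisfies $V_K(g)=\mu(M)$ and
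\begin{equation}\label{optimal}
S_\mu=K|dF|^2+2(n-1)f-n(n-1).
\end{equation}
\end{lem}
\begin{proof}
By \eqref{ground} and \eqref{super},
\[E_K(g,\mu)\le\int\Big(1-\log\frac{d\mu}{d\varpi}-\tau\Big|\nabla\log\frac{d\mu}{d\mu_0}\Big|^2\Big)d\mu,\]
which is the stated inequality. In terms of $\phi=e^{-f/2}$, equation \eqref{optimal} reads
\[-4\Delta\phi+\big(R_g-K|dF|^2+n(n-1)+4(n-1)\log\phi\big)\phi=0.\]
Small and large constants are sub- and supersolutions, so a solution exists. For this solution, \eqref{super} is an equality with $\mu_0=\varpi=\mu$.
\end{proof}

We often use the following consequence of the bound $|s-1|\le\ve+C_\ve\cD(s)$: if $\varpi_j(M_j)$ is bounded and $\int\cD(d\mu_j/d\varpi_j)\,d\varpi_j\to0$, then $\|\mu_j-\varpi_j\|\to0$.

Conformal changes improve the lower bound that defines $\cV$. Put $c_0=\frac{\tau}{n-2}$ and
\[\Lambda(f)=\frac{n-2}2\big(e^{-2f/(n-2)}-1\big)+f.\]
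This function is convex, and it is positive except at $f=0$.

\begin{lem}\label{reserve}
If $\cV(K)>0$, then every triple has a weight $\tilde\mu$, with potential $\tilde f$, such that
\[E_K(g,\tilde\mu)\ge\cV(K)\deg F+\int\big(c_0|\nabla\tilde f|^2+\Lambda(\tilde f)\big)d\tilde\mu.\]
\end{lem}
\begin{proof}
The quantity $R_g-K|dF|^2$ transforms conformally like scalar curvature. Suppose the operator $-\frac{4(n-1)}{n-2}\Delta+R_g-K|dF|^2$ is nonnegative on some component. Then that component has a conformal metric with $R-K|dF|^2\ge0$. Scaling this metric down and using Lemma \ref{compare} gives $\cV(K)=0$, a contradiction.

So the first eigenvalue is negative on each component. By the method of sub- and supersolutions, there is $\phi>0$ such that $\hat g=\phi^{4/(n-2)}g$ has $R_{\hat g}-K|dF|_{\hat g}^2=-n(n-1)$. By \eqref{optimal}, $V_K(\hat g)=\vol(\hat g)$, so $\vol(\hat g)\ge\cV(K)\deg F$.

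Let $\tilde\mu=\phi^2d\vol_g$. The equation for $\phi$ gives
\[E_K(g,\tilde\mu)=\frac n2\vol(\hat g)+\int\Big(c_0|\nabla\tilde f|^2+\tilde f+1-\frac n2\Big)d\tilde\mu.\]
Since $\vol(\hat g)=\int e^{-2\tilde f/(n-2)}d\tilde\mu$, the right side equals $\vol(\hat g)+\int(c_0|\nabla\tilde f|^2+\Lambda(\tilde f))\,d\tilde\mu$.
\end{proof}

Fix $K_*>0$ at which $\cV$ is differentiable. Let $\hat X\to X$ be a connected covering of finite degree $N$. A map to $\hat X$ is also regarded as a map to $X$.

\begin{defn}\label{minseq}
Consider a sequence $(M_j,g_j,F_j,K_j)$, where $F_j:M_j\to\hat X$ has degree $d_j$ and $K_j\to K_*$. Let $\mu_j$ be the optimal weights. \emph{Along such a sequence, all integrals and measures on $M_j$, including $E$ and $V$, are divided by $d_j$.} The sequence is \emph{minimizing} if
\[V_{K_j}(g_j)\to N\cV(K_*)\qquad\text{and}\qquad\sup_j\int|dF_j|^2d\mu_j<\infty.\]
\end{defn}

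We usually omit the index $j$.

\begin{lem}\label{struwe}
If $V_{K_j}(g_j)\to N\cV(K_*)$, then we can decrease $K_j$ by $o(1)$ so that the sequence becomes minimizing. This changes $\mu_j$ by $o(1)$ in total variation.
\end{lem}
\begin{proof}
Choose positive $\eta\to0$ with $\eta\ge|K-K_*|+|V_K(g)-N\cV(K_*)|$. Let $\mu'$ be optimal for $K'=K-\eta$. Differentiability at $K_*$ gives $V_{K'}(g)\ge N\cV(K')\ge N\cV(K_*)-C\eta$. Hence
\[N\cV(K_*)+\eta\ge V_K(g)\ge E_K(g,\mu')=V_{K'}(g)+\tau\eta\int|dF|^2d\mu'.\]
So the energy is bounded and $V_K(g)-E_K(g,\mu')\to0$. Apply Lemma \ref{compare}.
\end{proof}

In particular, minimizing sequences over $X$ exist.

\begin{lem}\label{fsmall}
Along a minimizing sequence, $\mu\{|f|>\ve\}\to0$ for each $\ve>0$.
\end{lem}
\begin{proof}
If $\cV(K_*)=0$, then $\mu(M)\to0$. Otherwise let $\tilde\mu=s\mu$ be given by Lemma \ref{reserve}. By Lemma \ref{compare}, $\int\cD(s)\,d\mu+\int\Lambda(\tilde f)\,d\tilde\mu\to0$. The claim follows because $f=\tilde f+\log s$.
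\end{proof}

Fix one minimizing sequence over $X$. Its pullback to any $\hat X$ is minimizing and satisfies
\begin{equation}\label{local}
\limsup_{j\to\infty}\int_{F^{-1}(B(p,R))}(1+|dF|)\,d\mu\le C(R)\qquad\text{for all }p\in\hat X,\ R>0,
\end{equation}
with a function $C(\cdot)$ that does not depend on $\hat X$. We fix this function.

The bound \eqref{local} passes to any other minimizing sequence $(M,g',F,K')$ with $g'\ge g$ and $\|\mu'-\mu\|\to0$. Indeed, for all Borel sets $U$ and all $t>0$,
\[\int_U|dF|_{g'}\,d\mu'\le\int_U|dF|_g\,d\mu+t\|\mu'-\mu\|+\frac1t\int|dF|_{g'}^2\,d\mu'.\]

\section{Construction of the Lipschitz functions}\label{sec:lip}

Fix $L>n-1$ and $\alpha>0$, and let $r_0=\operatorname{diam}X+1$. In this section $p\in\hat X$, and we are given a minimizing sequence over $\hat X$ that satisfies \eqref{local}. Write $U_p=F^{-1}(B(p,r_0))$. Fix $\gamma\in(0,\frac12)$ with $\gamma\mu_j(M_j)\le1$ for all $j$.

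\subsection{The gradient estimate}
The next result is our substitute for the entropy bound.

\begin{prop}\label{gradient}
There are a constant $C_1$, independent of $\hat X$, $p$ and the sequence, and smooth functions $\ell=\ell_j$ on $M_j$, such that
\[\int(|\nabla\ell|-L)_+\,d\mu\to0,\quad\limsup\int e^\ell d\mu\le C_1,\quad\limsup\mu\big(U_p\cap\{\ell<-1\}\big)\le\alpha.\]
\end{prop}

\begin{proof}
\emph{Step 1: the equation.} Fix $L_0\in(n-1,L)$. For $\ve\in(0,\frac1{10})$ put
\[c=\frac{1-\ve}{n-1},\qquad a(m)=\frac m{\sqrt{m^2+\ve^2}}.\]
Take $\ve$ so small that
\begin{equation}\label{gap}
(ca-3\ve)m^2-\ve-(n-1)\ge\ve m^2\qquad\text{for }m\ge L_0.
\end{equation}
Let $\zeta$ be smooth and nonincreasing, with $\zeta=1$ on $(-\infty,-1]$ and $\zeta=0$ on $[0,\infty)$. Let $\kappa\ge1$ be a constant to be chosen. Let $\chi:\hat X\to[0,1]$ be smooth, equal to $1$ on $B(p,r_0+1)$, and supported in $B(p,R_1)$, with
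\begin{equation}\label{slow}|\nabla\chi|\le\sqrt{\ve K_*}/(2\kappa).\end{equation}
The radius $R_1$ can be chosen independently of $\hat X$.

By Lemma \ref{existence}, there is a smooth $\ell$ with $\log\gamma\le\ell\le0$ and
\begin{equation}\label{elleq}
\Div_\mu(a\nu)+am=q:=\ve(1-\gamma e^{-\ell})-\kappa\chi(F)\zeta(\ell).
\end{equation}
Here $m$ and $\nu$ refer to $\ell$. Note that $-\kappa\le q\le\ve$. With $\rho=e^\ell$, the equation says that $\Div_\mu(\rho a\nu)=\rho q$.

Since $am\ge0$, every smooth $\xi\ge0$ satisfies $-\int\xi q\,d\mu\le\int|\nabla\xi|\,d\mu$. Take $\xi$ to be the pullback of a cutoff between $B(p,r_0)$ and $B(p,r_0+1)$. By \eqref{local},
\[\limsup\mu(U_p\cap\{\ell<-1\})\le C/\kappa,\]
with $C$ independent of $\hat X$. Choose $\kappa$ so that this is at most $\alpha$. Next, $\int\rho q\,d\mu=0$ gives $\limsup\int\rho\,d\mu\le1+\kappa C(R_1)/\ve=:C_1$.

It remains to prove the first assertion. From now on, $C$ may depend on everything except $j$ and the parameter $\sigma$ introduced below.

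\emph{Step 2: a pointwise inequality.} Choose a smooth nondecreasing function $\theta(m)\ge0$ with these properties:
\begin{itemize}
\item it vanishes exactly on $[0,L_0]$ and is constant for large $m$;
\item $\theta(m)/m^n$ is nondecreasing on $(0,\kappa/\ve]$.
\end{itemize}
For small $\sigma>0$ put $b=\sigma\theta\rho a$. All computations below take place where $m\ge L_0$. Let $z=\log a(m)$. By \eqref{elleq},
\[-H=m-\frac qa+\nu(z),\qquad\Div_\mu(b\nu)=\sigma\rho\big(\theta q+a\nu(\theta)\big).\]
Let $I=cbH^2-H\Div_\mu(b\nu)$. Expanding, and dropping the term $c\theta a\,\nu(z)^2$, we get
\[\frac I{\sigma\rho}\ge\theta\Big(cam^2+(1-2c)mq-(1-c)\frac{q^2}a\Big)+a\big(\nu(B_1)-q\,\nu(B_2)\big)+a\,\nu(\theta)\nu(z).\]
Here $B_1$ and $B_2$ are the bounded functions of $m$ that vanish on $[0,L_0]$ and satisfy
\[dB_1=m\,(d\theta+2c\theta\,dz),\qquad dB_2=d\Big(\frac\theta a\Big)+\frac{2c\theta}a\,dz.\]
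Since $a\ge1-\ve^2$ for $m\ge L_0$, we have $\theta\le aB_2\le2\theta$.

Let $Z=(B_1-qB_2)\rho a\nu$, which is a bounded vector field. Then
\[\rho a\big(\nu(B_1)-q\,\nu(B_2)\big)=\Div_\mu Z-\rho q(B_1-qB_2)+\rho aB_2\,\nu(q).\]
After this substitution, the coefficient of $\rho q^2$ is $B_2-(1-c)\theta/a\ge0$. The coefficient of $\rho q$ is
\[B_3=(1-2c)\theta m-B_1=-2c\theta m+\int_0^m\theta(s)\,ds-2c\int_0^m\theta(s)s\,dz(s).\]
We have $|B_3|\le3\theta m$. For $m\le\kappa/\ve$ we also have $B_3\le0$, because there $\int_0^m\theta\le\theta m/(n+1)$. Since $-\kappa\le q\le\ve$, it follows that $qB_3\ge-3\ve\theta m^2$ for all $m$.

Finally, $q$ is increasing in $\ell$, so $\nu(q)\ge-\kappa|\nabla\chi||dF(\nu)|$. By \eqref{slow}, for large $j$,
\[aB_2\,\nu(q)\ge-\theta\big(Ka|dF(\nu)|^2+\ve\big).\]
Combining these estimates with \eqref{gap}, we obtain
\begin{equation}\label{pointwise}
I+Kb|dF(\nu)|^2-(n-1)b\ \ge\ \sigma\Div_\mu Z+\ve\sigma\rho\theta m^2+\sigma\rho a\,\nu(\theta)\nu(z).
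\end{equation}

\emph{Step 3: testing minimality.} Suppose $\cV(K_*)>0$. Stretch $g$ across the level sets of $\ell$, with $1-W^{-2}=b$. The new metric $g'$ is smooth.

We have $\nabla^\Sigma\log W=\vartheta\,\nabla^\Sigma\log m$, where
\[0\le\vartheta=\frac{\sigma\rho m(\theta a)'}{2(1-b)}\le C\sigma.\]
Thus $T\ge0$ and $|\nabla^\Sigma\log W|^2\le C\sigma T$. Put
\[G=bH^2+\sigma\rho a\,\nu(\theta)\nu(z)+T.\]
All three terms are nonnegative. Since $d\theta/dz$ is bounded and $\nu(b)=\Div_\mu(b\nu)-bH$,
\begin{equation}\label{errors}
(\Div_\mu(b\nu))^2+(bH)^2+|\nabla\log W|^2\le C\sigma G+C\sigma^2.
\end{equation}

Apply Lemma \ref{reserve} to $g'$, and write the resulting weight as $\tilde\mu=s\mu$. Let $\tilde f$ be its potential with respect to $g$. By the definition of $E_K$,
\[E_K(g',\tilde\mu)=E_K(g,\tilde\mu)-\tau\int\Big(Kb|dF(\nu)|^2+S'_{\tilde\mu}-S_{\tilde\mu}-2(n-1)\log W\Big)d\tilde\mu.\]
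We bound the left side from below by Lemma \ref{reserve}, and $E_K(g,\tilde\mu)$ from above by Lemma \ref{compare}. We also use $2\log W\le b+C\sigma^2$ and
\[|\nabla(\tilde f+\log W)|_{g'}^2\ge\tfrac14|\nabla\tilde f|^2-|\nabla\log W|^2.\]
With $\delta_j=V_K(g)-N\cV(K)\to0$, this gives
\begin{multline}\label{master}
\int\cD(s)\,d\mu+\tau\int\Big(|\nabla\log s|^2+\frac{|\nabla\tilde f|^2}{4(n-2)}-|\nabla\log W|^2\\+Kb|dF(\nu)|^2+S'_{\tilde\mu}-S_{\tilde\mu}-(n-1)b-C\sigma^2\Big)d\tilde\mu\le\delta_j.
\end{multline}

Now apply \eqref{stretch1} with the weight $\tilde\mu$. Its divergence term integrates to zero. Writing $k=\nu(\log s)$, its last term is $-(H+k)(\Div_\mu(b\nu)+bk)$. The ordinary mean curvature of the level sets is $H+k+\nu(\tilde f)$, so
\[|\II|^2\ge\Big(c+\frac\ve{2(n-1)}\Big)H^2-C\big(k^2+|\nabla\tilde f|^2\big).\]
Together with \eqref{errors} and $b\le C\sigma$, this shows that $\int(S'_{\tilde\mu}-S_{\tilde\mu})\,d\tilde\mu$ is at least
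\[\int\Big(I+\frac{\ve bH^2}{2(n-1)}+T-\frac{k^2}4-C\sigma\big(G+k^2+|\nabla\tilde f|^2\big)-C\sigma^2\Big)d\tilde\mu.\]
Insert this and \eqref{pointwise} into \eqref{master}, and use
\[\sigma\int\Div_\mu Z\,d\tilde\mu=-\sigma\int Z(\log s)\,d\tilde\mu\ge-\int\Big(\frac14|\nabla\log s|^2+C\sigma^2\Big)d\tilde\mu.\]
For small $\sigma$, every term with the factor $C\sigma$ is absorbed. Also $\tilde\mu(M)\le C+C\int\cD(s)\,d\mu$. We conclude that
\[\int\cD(s)\,d\mu+\int|\nabla\log s|^2d\tilde\mu+\sigma\int\rho\theta m^2d\tilde\mu\le C(\delta_j+\sigma^2).\]
Take $\sigma=\sqrt{\delta_j}+1/j$. Then
\begin{equation}\label{three}
\int\cD(s)\,d\mu+\int|\nabla\log s|^2d\tilde\mu+\int\rho\theta m^2d\tilde\mu\to0.
\end{equation}

\emph{Step 4: conclusion.} Since $\rho\ge\gamma$ and $\theta(L)>0$, \eqref{three} shows that the integral of $(m-L)_+$ over $\{s\ge\frac12\}$ tends to zero.

For the remaining set, let $\omega=\omega(s)\in[0,1]$ be a cutoff equal to $1$ for $s\le\frac12$ and to $0$ for $s\ge\frac34$. By \eqref{elleq} and \eqref{three},
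\[\int\omega\,am\,d\mu\le\ve\mu\{s\le\tfrac34\}+\int|\nabla\omega|\,d\mu\to0.\]
As $(m-L)_+\le2am$, this finishes the proof when $\cV(K_*)>0$. If $\cV(K_*)=0$, then $\mu(M)\to0$, and the last inequality with $\omega\equiv1$ suffices.
\end{proof}

\subsection{From an integral bound to a pointwise bound}
We now stretch the metric to obtain a function that is $L$-Lipschitz everywhere.

\begin{prop}\label{lipschitz}
There are constants $C_0$ and $t_0$, independent of $\hat X$, $p$ and the given sequence, with the following property. There are a minimizing sequence $(M,g',F,K')$ with $g'\ge g$ and $\|\mu'-\mu\|\to0$, and smooth functions $v=v_j\le1$, such that
\[|\nabla v|_{g'}\le L,\quad\limsup\int e^vd\mu\le C_0,\quad\limsup\mu\big(U_p\cap\{v<-t_0\}\big)\le2\alpha.\]
\end{prop}
\begin{proof}
Let $\ell$ be given by Proposition \ref{gradient}. Choose positive numbers $\lambda=\lambda_j\to0$ with $\int(|\nabla\ell|-L)_+\,d\mu=o(\lambda)$. Define $W(m)$ by
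\[W^2=\big((1+\epsilon m^2)^k+(m/L)^{2k}\big)^{1/k}.\]
Here $\epsilon>0$ is so small, and the integer $k$ so large, that
\[\max(1,m/L)\le W\le(1+\lambda^4)\max(1,m/L).\]
Then $0\le mW'/W\le1$. The function $\beta=\sqrt{1-W^{-2}}$ satisfies the hypotheses on $a$ in Lemma \ref{existence}, and $\beta\le2\lambda^2$ on $[0,L]$.

Let $\chi_0:\hat X\to[0,1]$ be a cutoff between $B(p,r_0)$ and $B(p,r_0+1)$ with $|\nabla\chi_0|\le2$. Solve
\begin{equation}\label{veq}
\Div_\mu(\beta\nu)=\lambda\big(e^v-\chi_0(F)-\gamma\big),\qquad\log\gamma\le v\le\log2,
\end{equation}
where $m$ and $\nu$ now refer to $v$. Integrating gives $\limsup\int e^vd\mu\le C(r_0+1)+1=:C_0$. Multiplying by $v$ gives $\int\beta m\,d\mu\le C\lambda$. Since $W-1\le\lambda^4+C\beta m$,
\begin{equation}\label{Wsmall}\int(W-1)\,d\mu\to0.\end{equation}

Let $g'=g+(W^2-1)m^{-2}dv^2$. This is a smooth metric, and $|\nabla v|_{g'}=m/W\le L$. We have $T\ge0$ because $0\le mW'/W\le1$. So \eqref{stretch2} and \eqref{veq} give
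\[S'_\mu\ge S_\mu-4\lambda|dF|\]
where $m>0$. This extends to the closure of that set by continuity, and elsewhere $g'=g$.

Put $K'=K-\lambda$. Then $K'|dF|_{g'}^2-S'_\mu\le K|dF|^2-S_\mu+4\lambda$. By \eqref{optimal}, condition \eqref{super} holds for $(g',K')$ with $\mu_0=\mu$ and $\varpi=e^{4\tau\lambda}W\mu$. By \eqref{Wsmall}, $\|\varpi-\mu\|\to0$. Lemma \ref{compare} now shows that $V_{K'}(g')\to N\cV(K_*)$, and that the optimal weight of $g'$ differs from $\mu$ by $o(1)$. Decrease $K'$ as in Lemma \ref{struwe}.

It remains to bound $v$ from below. Choose $t_1\ge0$ with $C_1e^{-t_1}\le\alpha$. Let $\xi=\min\{1,(\ell-t_1-v)_+\}$, and multiply \eqref{veq} by $\xi$. We obtain
\begin{align*}
\lambda\int\xi\big(e^v-\chi_0(F)-\gamma\big)d\mu&\ge\int_{\{0<\xi<1\}}\beta\,(m-|\nabla\ell|)\,d\mu\\
&\ge-\int(|\nabla\ell|-L)_+\,d\mu-2L\lambda^2\mu(M)=-o(\lambda).
\end{align*}
Hence $\int\xi\chi_0(F)\,d\mu\le e^{-t_1}\int e^\ell d\mu+o(1)\le\alpha+o(1)$. On $U_p\cap\{\ell\ge-1\}\cap\{v<-t_1-2\}$ we have $\xi\chi_0(F)=1$. So we may take $t_0=t_1+2$.
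\end{proof}

\section{A measure estimate for $\mu$-bubbles}\label{sec:measure}

Let $\mathcal N^n$ be a complete oriented Riemannian manifold with a weight $\mu$. Let $u:\mathcal N\to\RR^n$ be smooth and proper, of degree $d$. Let $A$ be a smooth field of lower triangular matrices with positive diagonal entries. Assume that $|du|$, $|A|$, $|A^{-1}|$, $|\nabla A|$ and $|S_\mu|$ are bounded. For $t\in\RR^n$ put $h_t=A(t-u)$ and
\begin{equation}\label{J}
\Theta_t=2\|dh_t\|_1-|h_t|^2-S_\mu,\qquad J_t=\frac1{\det A}\Big(\frac{(\Theta_t)_+}{2n}\Big)^n.
\end{equation}
The inequality $\Theta_t<0$ is a vector-valued form of \eqref{mu}.

\begin{prop}\label{measure}
If $n\le7$, then for every compact set $B\subset\RR^n$,
\[|d|\,|B|\le\int_{\mathcal N}\ \sup_{t\in B}J_t\ d\vol.\]
\end{prop}

\begin{proof}
\emph{Step 1: reduction to a band.} Let $R$ be large and $I=(-R-1,R+1)$. Choose an increasing diffeomorphism $\Pi:I\to\RR$ such that
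\begin{itemize}
\item $\Pi$ is the identity on $[-R,R]$;
\item $|\Pi|\ge\dist(\cdot,\partial I)^{-2}$ near $\partial I$;
\item $\Pi'\le C(1+|\Pi|^{3/2})$, with $C$ independent of $R$.
\end{itemize}
On $u^{-1}(I^n)$, replace $u$ by $\Pi(u)$, componentwise. Where some $|u_a|\ge R$, we have for $t\in B$
\[|h_t|\ge C^{-1}|\Pi(u)|,\qquad|dh_t|\le C|\Pi(u)|^{3/2}.\]
For large $R$ it follows that $J_t=0$ there. So the replacement does not increase the integral.

Regard $I$ as an arc in each factor of the torus $T^{n-1}$. By the disk theorem, there is an embedding of $\bar I\times T^{n-1}$ in $\RR^n$ that is the identity on $\bar I^n$. Let $\mathcal N_n$ be the preimage under $u$ of $I\times T^{n-1}$. It carries a proper map to $I\times T^{n-1}$ of degree $\pm d$, which extends $u|_{u^{-1}(I^n)}$.

We prove the following statement by induction on $k=1,\dots,n$.

\smallskip
\emph{Let $\mathcal N_k$ be a precompact open subset of an oriented weighted $k$-manifold. Let $u:\mathcal N_k\to I\times T^{k-1}$ be proper and of degree $\pm d$. Let $h_t=A(t-\Pi(u))+e$, where $A$ is a triangular $k\times k$ matrix as above, and where $u$, $A$ and $e$ are smooth up to the boundary. Define $J_t$ on $u^{-1}(I^k)$ by \eqref{J}, with $k$ in place of $n$, and let it be zero elsewhere. Then $|d||B|\le\int\sup_BJ_t\,d\vol$ for compact $B\subset\RR^k$.}
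\smallskip

Let $\Phi=\sup_BJ_t$. It is nonnegative and lower semicontinuous. We may assume that it is integrable and that $d\ne0$.

\emph{Step 2: the first family of bubbles.} Write $t=(s,t')$. The first component of $h_t$ is
\[h^1_s=A_{11}(s-\Pi(u_1))+e_1.\]
It is defined on all of $\mathcal N_k$ and does not depend on $t'$. It tends to $+\infty$ at one end of the band and to $-\infty$ at the other, at least as fast as a multiple of $\dist(\cdot,\partial\mathcal N_k)^{-2}$. Small distance neighborhoods of the two ends have mean curvature at most $C/\dist$ in the barrier sense, so they are barriers.

As in \cite[Proposition 12]{CL}, there is therefore a minimizer $\Omega_s$ of
\[\int_{\partial^*\Omega}e^{-f}d\mathcal H^{k-1}-\int(\chi_\Omega-\chi_{\Omega_{\rm ref}})\,h^1_s\,d\mu\]
among sets that contain a neighborhood of the first end and avoid a neighborhood of the second. Here $\Omega_{\rm ref}$ is a fixed such set. Since $k\le7$, the boundary $\Sigma_s=\partial\Omega_s\cap\mathcal N_k$ is a smooth closed hypersurface \cite{Maggi}. Its weighted mean curvature is $H=h^1_s$. It is homologous to a level set of $u_1$, so $(u_2,\dots,u_k):\Sigma_s\to T^{k-1}$ has degree $\pm d$.

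Because $h_s^1$ is strictly increasing in $s$, comparing unions and intersections shows that $\Omega_s\subset\Omega_{s'}$ for $s<s'$, for any choice of minimizers. Hence for almost every $s$ the minimizer is unique, and the monotone functions
\[s\mapsto\vol(\Omega_s),\qquad\mathcal M(s)=\int_{\Omega_s}\Phi\,d\vol\]
are differentiable at $s$. Fix such an $s$ and write $\Sigma=\Sigma_s$.

As $\epsilon\downarrow0$, the hypersurfaces $\Sigma_{s+\epsilon}$ converge smoothly to $\Sigma$. They are normal graphs of functions $\varphi_\epsilon\ge0$ with $\int_\Sigma\varphi_\epsilon\le C\epsilon$. Subtracting the two mean curvature equations gives a linear elliptic equation for $\varphi_\epsilon$. Its coefficients converge smoothly, and its right side is $\epsilon(A_{11}+o(1))$. By interior estimates, a subsequence of $\varphi_\epsilon/\epsilon$ converges smoothly to a function $\psi\ge0$. The limit equation says that under the normal variation with speed $\psi$,
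\begin{equation}\label{lapse}
\partial H=\psi\,\nu(h^1_s)+A_{11}.
\end{equation}
The left side is $-\Delta_\Sigma\psi$ plus lower order terms in $\psi$. Since $A_{11}>0$, the function $\psi$ has no zeros. By Fatou's lemma,
\begin{equation}\label{fatou}\mathcal M'(s)\ge\int_\Sigma\psi\,\Phi\,d\mathcal H^{k-1}.\end{equation}

\emph{Step 3: descent.} Give $\Sigma$ the weight $\psi e^{-f}d\mathcal H^{k-1}$. Lemma \ref{foliation} and \eqref{lapse} give
\[S^\Sigma\ge S_\mu+(h^1_s)^2+2\nu(h^1_s)+2A_{11}/\psi.\]
Let $h'$ consist of the remaining components of $h_t$, restricted to $\Sigma$. The norm $\|dh\|_1$ is the maximum of $\sum_adh^a(e_a)$ over orthonormal frames. Therefore $\|dh'\|_1-\nu(h^1_s)\le\|dh_t\|_1$, and so
\begin{equation}\label{descent}
\Theta^\Sigma_{t'}:=2\|dh'\|_1-|h'|^2-S^\Sigma\le\Theta_t-2A_{11}/\psi.
\end{equation}

If $k=1$, then $\Sigma$ consists of at least $|d|$ points and $\Theta^\Sigma=0$. Hence $\psi J_s\ge1$ at each of these points.

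If $k\ge2$, the arithmetic-geometric mean inequality and \eqref{descent} give
\[\frac{A_{11}}\psi\Big(\frac{(\Theta^\Sigma_{t'})_+}{2(k-1)}\Big)^{k-1}\le\Big(\frac{(\Theta_t)_+}{2k}\Big)^k.\]
That is, $J^\Sigma_{t'}\le\psi J_t$. The induction hypothesis applies to $\Sigma\cap\{u_2\in I\}$ and the section $B_s=\{t':(s,t')\in B\}$.

In both cases, \eqref{fatou} yields $\mathcal M'(s)\ge|d||B_s|$. Integrating in $s$ completes the induction.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We need one algebraic fact from \cite[Appendix B]{BCG95}. If $n\ge3$ and $P$ is a positive semidefinite symmetric $n\times n$ matrix with $\tr P\le1$, then
\begin{equation}\label{algebra}
(\det P)^{1/2}\le\Big(\frac{\sqrt n}{n-1}\Big)^n\det(1-P).
\end{equation}
It is stated there for $\tr P=1$, and the general case follows by monotonicity.

For small $r>0$ we set
\[\delta=r^{7/4},\qquad\eta=r^{5/4},\qquad\lambda=r^{-17/8}.\]
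These exponents are chosen so that, as $r\to0$,
\begin{equation}\label{scales}
\frac{r^2}\delta,\qquad\frac{\eta^{3/2}}\delta,\qquad\frac\delta\eta,\qquad\frac{\lambda\delta^2}\eta,\qquad\frac1{r\sqrt\lambda}\qquad\text{all tend to }0.
\end{equation}

\begin{lem}\label{regularized}
Let $n\ge4$. Uniformly in $P$ as above, as $r\to0$,
\[\det(P+\eta)^{1/2}\le\Big(\Big(\frac{\sqrt n}{n-1}\Big)^n+o(1)\Big)\det(1-P+\delta).\]
\end{lem}
\begin{proof}
Let $1-s$ be the largest eigenvalue of $P$. The others are at most $s$. If $s\le s_0\le\frac12$, the left side is at most $C(s^{3/2}+\eta^{3/2})$, while $\det(1-P+\delta)\ge2^{-n}(s+\delta)$. By \eqref{scales}, the claim holds in this range once $s_0$ is fixed small enough. For $s\ge s_0$ we have $\det(1-P)\ge s_0^n$, and the claim follows from \eqref{algebra} by continuity.
\end{proof}

\begin{prop}\label{final}
If $4\le n\le7$, then $\cV(K)\ge|X|$ for all $K>0$.
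\end{prop}

\begin{proof}
By monotonicity, it suffices to treat a point $K_*$ of differentiability. Fix $L>n-1$ and $\ve\in(0,1)$. The remaining parameters are chosen in the order $r$, $\alpha$, $R$, $\hat X$, $j$. We write $o(1)$ for quantities that tend to zero with $r$, uniformly in all later choices. Constants $C$ depend only on $n$, $L$ and $K_*$. Constants $C_r$ may also depend on $r$.

\emph{Step 1: a partition of unity.} Given $\alpha$, let $C_0$ and $t_0$ be as in Proposition \ref{lipschitz}, and put $\Gamma=2C_0e^{t_0}/\alpha$. Let $R>r_0$ be large compared with $\Gamma/\delta$. Since $\pi_1(X)$ is residually finite, there is a finite cover $\hat X$ with injectivity radius greater than $2R$. Let $N$ be its degree, and let $\mathcal P\subset\hat X$ be the preimage of a point of $X$. The $N$ balls $B(p,r_0)$, $p\in\mathcal P$, cover $\hat X$.

Pull back the fixed minimizing sequence to $\hat X$, and apply Proposition \ref{lipschitz} successively for each $p\in\mathcal P$. At each step \eqref{local} is preserved, the metric increases, and the weight changes by a measure that tends to zero. So the conclusions for the earlier points remain true.

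For large $j$ we obtain $(M,g,F,K)$ with $K\ge K_*/2$, its optimal weight $\mu$, and $L$-Lipschitz smooth functions $v_p$. They satisfy
\[\mu(M)\le N(\cV(K_*)+\ve),\quad\int e^{v_p}d\mu\le2C_0,\quad\mu(U_p\cap\{v_p<-t_0\})\le3\alpha.\]
By Lemma \ref{fsmall}, we may also assume that $\mu\{|f|>\ve\}\le\alpha$.

Let $\tilde M$ be the pullback of the universal cover $\HH^n\to\hat X$, and denote the lift of $F$ again by $F:\tilde M\to\HH^n$. Let $\tilde{\mathcal P}\subset\HH^n$ be the preimage of $\mathcal P$. For $p\in\tilde{\mathcal P}$, let $v_p$ be the lift of the function attached to the image of $p$. Let $\chi_p$ be a smooth cutoff in $\dist(F,p)$, equal to $1$ up to $R$ and to $0$ beyond $2R$, with $|d\chi_p|\le2|dF|/R$. Define
\[Z=\sum_{p\in\mathcal P}e^{v_p},\qquad Z'=\sum_{p\in\tilde{\mathcal P}}\chi_pe^{v_p},\qquad\rho_p=\omega\Big(\log\frac Z{\Gamma Z'}\Big)\frac{\chi_pe^{v_p}}{Z'}.\]
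Here $\omega$ is a fixed cutoff, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

Call a point \emph{good} if $Z\le\Gamma Z'$ and $|f|\le\ve$ there. We have $\mu\{Z>2C_0/\alpha\}\le\alpha N$ and $\mu\{Z'<e^{-t_0}\}\le3\alpha N$. So the set of points of $M$ that are not good has measure at most $5\alpha N$.

For large $R$, the terms involving $d\chi_p$ contribute at most $C\Gamma|dF|/R\le\delta|dF|$ to $\sum_p|d\rho_p|$. Hence
\begin{equation}\label{rhoall}\sum_p\rho_p\le1,\qquad\sum_p|d\rho_p|\le C+\delta|dF|\end{equation}
everywhere. At good points, $\sum_p\rho_p=1$ and
\begin{equation}\label{rhogood}
d\rho_p=\rho_p\Big(dv_p-\sum_{p'}\rho_{p'}dv_{p'}\Big)+e_p,\qquad\sum_p|e_p|\le\delta|dF|.
\end{equation}

\emph{Step 2: a family of maps to $\RR^n$.} The function $b_p(y)=\log\cosh\dist(y,p)$ on $\HH^n$ satisfies $|db_p|<1$ and $\nabla^2b_p=g_{\HH}-db_p\otimes db_p$. For $x\in\tilde M$ and $y\in\HH^n$ put
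\[\Phi_x(y)=\sum_p\rho_p(x)b_p(y)+\frac\delta2\dist(y,F(x))^2,\qquad P(x,y)=\sum_p\rho_p(x)\,db_p\otimes db_p.\]
If $x$ is good, then $\nabla^2\Phi_x\ge1-P+\delta$.

Fix $y$, and identify $T_y\HH^n$ with $\RR^n$ isometrically. Define $u:\tilde M\to\RR^n$ by
\[u(x)=\nabla\Phi_x(y)=\sum_p\rho_p(x)\nabla b_p(y)-\delta\exp_y^{-1}F(x).\]
This map is proper and has degree $\pm d_j$. Recall that $\exp_y^{-1}$ is $1$-Lipschitz.

Let $A(x)$ be the lower triangular matrix with positive diagonal and $A(P+\eta)A^{T}=1$. Then
\[|A|\le C\eta^{-1/2},\qquad|A^{-1}|\le C,\qquad\sum_p\rho_p|A\nabla b_p|^2\le n.\]
The matrix $(dA)A^{-1}$ is triangular, with symmetric part $-\frac12A(dP)A^T$. So
\[|(dA)A^{-1}|\le C\sum_p|d\rho_p||A\nabla b_p|^2.\]
We apply Proposition \ref{measure} to $u$, the matrix $\lambda A$, and $B=\{|t|\le r\}$. Here $h_t=\lambda A(t-u)$ and
\[dh_t=-\lambda A\,du+(dA)A^{-1}h_t.\]

\emph{Step 3: good points.} By \eqref{rhogood} and the Cauchy--Schwarz inequality,
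\[\|A\,du\|_1\le\sqrt n\,L+C\delta\eta^{-1/2}|dF|,\qquad|(dA)A^{-1}|\le C\big(1+\delta\eta^{-1}|dF|\big).\]
By \eqref{optimal}, $-S_\mu\le C-K|dF|^2$. For small $r$, the terms $-K|dF|^2$ and $-|h_t|^2$ absorb the terms linear in $|dF|$ and $|h_t|$. Using \eqref{scales},
\[\Theta_t\le2\lambda\sqrt n\,L+C\Big(1+\frac{\lambda^2\delta^2}\eta\Big)-\frac{|h_t|^2}2=2\lambda\sqrt n\,(L+o(1))-\frac{|h_t|^2}2.\]
So $J_t=0$ unless $|t-u|\le C\lambda^{-1/2}$, which forces $|u|\le(1+o(1))r$. By Lemma \ref{regularized},
\[J_t\le\Big(\frac{L+o(1)}{\sqrt n}\Big)^n\det(P+\eta)^{1/2}\le\Big(\Big(\frac L{n-1}\Big)^n+o(1)\Big)\det\nabla^2\Phi_x(y).\]
At most one eigenvalue of $P$ exceeds $\frac12$, so Lemma \ref{gradientmap} below applies to $\Phi_x$. Since $r^2/\delta\to0$, the integral over $y\in\HH^n$ of our bound for $\sup_BJ_t$ is at most
\begin{equation}\label{goodint}\Big(\Big(\frac L{n-1}\Big)^n+o(1)\Big)\omega_nr^n.\end{equation}

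\emph{Step 4: the remaining points.} By \eqref{rhoall},
\[\|A\,du\|_1\le C_r(1+|dF|),\qquad|(dA)A^{-1}|\le C_r+C\delta\eta^{-1}|dF|.\]
The same absorption and \eqref{optimal} give
\[\Theta_t\le C_r-2(n-1)f-\tfrac12|h_t|^2.\]
Write $f_-=\max(-f,0)$. Then $J_t\le C_r(1+f_-)^n$. Moreover, $J_t=0$ unless $f\le C_r$ and
\[\delta\,\dist(y,F(x))\le1+|u|\le C_r(1+f_-)^{1/2}.\]
The integral of this bound over $y\in\HH^n$ vanishes if $f>C_r$. Otherwise it is at most
\begin{equation}\label{badint}C_r(1+f_-)^n\exp\big(C_r(1+f_-)^{1/2}\big)\le C_re^{-f}.\end{equation}

\emph{Step 5: integration.} The bounds for $\sup_BJ_t$ found in Steps 3 and 4 do not depend on the identification of $T_y\HH^n$ with $\RR^n$. They are invariant under the diagonal action of $\pi_1(\hat X)$ on $(x,y)$.

Integrate the inequality of Proposition \ref{measure} over $y$ in a fundamental domain for $\hat X$. By invariance, we may integrate instead over $x\in M$ and $y\in\HH^n$. The degree $d_j$ cancels against the normalization in Definition \ref{minseq}. Since $d\vol=e^fd\mu$, \eqref{goodint} and \eqref{badint} give
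\[N|X|\,\omega_nr^n\le\Big(\Big(\frac L{n-1}\Big)^n+o(1)\Big)\omega_nr^ne^\ve\,N(\cV(K_*)+\ve)+C_r\alpha N.\]
Divide by $N\omega_nr^n$. The parameters $R$, $\hat X$ and $j$ no longer appear. Let $\alpha\to0$, then $r\to0$, and finally $\ve\to0$ and $L\to n-1$. We obtain $|X|\le\cV(K_*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume that $F$ is smooth and, after reversing the orientation of $M$ if necessary, that its degree is positive. Let $\mu=e^{-f}d\vol_g$. By Proposition \ref{final} and Lemma \ref{compare}, for every $K>0$,
\[|X|\deg F\le V_K(g)\le\int_M\exp\Big(\tau\big(K|dF|^2-S_\mu\big)-\frac n2\Big)d\vol_g.\]
Let $K\to0$.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{thm1} and \ref{yamabe}]
Theorem \ref{thm2} with $f=0$ gives the inequality in Theorem \ref{thm1}. It also shows that equality forces $R_g\equiv-n(n-1)$.

By scaling, the inequality rules out metrics with $R\ge0$ on $M$. So each conformal class contains a metric $\hat g$ with $R_{\hat g}=-n(n-1)$, and its Yamabe constant is $-n(n-1)\vol(M,\hat g)^{2/n}$. This gives the upper bound in Theorem \ref{yamabe}. For $M=X$ the bound is attained by $g_X$.

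Finally, suppose equality holds in Theorem \ref{thm1}. Then the conformal class of $g$ maximizes the Yamabe constant, and this constant is negative. By the implicit function theorem, $\hat g$ depends smoothly on the conformal class near that of $g$. The first variation of the normalized total scalar curvature then shows that $g$ is Einstein; see \cite{Schoen89}. Thus $\Ric_g=-(n-1)g$, and Theorem \ref{BCG} applies.
\end{proof}

\appendix
\section{Gradients of convex functions on hyperbolic space}

In Euclidean space the next lemma is the change of variables formula. What matters for us is that curvature produces an error of order $r^2/\delta$, and not $r/\delta$.

\begin{lem}\label{gradientmap}
Let $\Phi$ be a smooth function on $\HH^n$ with $\nabla^2\Phi\ge\delta>0$. Suppose that at each point, at most one eigenvalue of $\nabla^2\Phi$ is less than $\frac12$, and that $\delta\le1$. If $r^2/\delta$ is sufficiently small, depending on $n$, then
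\[\int_{\{|\nabla\Phi|\le r\}}\det\nabla^2\Phi\ \le\ \Big(1+\frac{C(n)r^2}\delta\Big)\omega_nr^n.\]
\end{lem}
\begin{proof}
Let $\xi=\nabla\Phi$ and $Q=\nabla^2\Phi$. The field $\xi$ has exactly one zero, which is nondegenerate, and $|\xi|$ is proper. Put $\mathcal M(s)=\int_{\{|\xi|\le s\}}\det Q$. Then $\mathcal M(s)/s^n\to\omega_n$ as $s\to0$.

Let $Q^*$ be the cofactor matrix of $Q$. The divergence of $Q^*$ is a sum of $(n-2)$-minors of $Q$, multiplied by the commutators $\nabla_iQ_{jk}-\nabla_jQ_{ik}$. These are curvature terms of size at most $|\xi|$. By the assumption on the eigenvalues,
\[|\Div Q^*|\le C|\xi|\,\delta^{-1}\det Q.\]
On $\{0<|\xi|<s\}$, the identity $Q^*Q=\det Q$ gives
\[\Div\big((|\xi|^{-n}-s^{-n})Q^*\xi\big)=-ns^{-n}\det Q+(|\xi|^{-n}-s^{-n})\langle\Div Q^*,\xi\rangle.\]
This vector field vanishes on $\{|\xi|=s\}$, and its flux out of the zero of $\xi$ is $n\omega_n$. Therefore
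\[\frac{\mathcal M(s)}{s^n}\le\omega_n+\frac C\delta\int_0^st^{2-n}\,d\mathcal M(t).\]
Let $\mathcal M_*=\sup_{s\le r}\mathcal M(s)/s^n$, which is finite. For $s\le r$, integration by parts bounds the last integral by $C\mathcal M_*r^2$. So $\mathcal M_*\le\omega_n+C\mathcal M_*r^2/\delta$, and the claim follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AST} I. Agol, P. Storm and W. Thurston, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, J. Amer. Math. Soc. 20 (2007), 1053--1077.

\bibitem{BCG91} G. Besson, G. Courtois and S. Gallot, \emph{Volume et entropie minimale des espaces localement sym\'etriques}, Invent. Math. 103 (1991), 417--445.

\bibitem{BCG95} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem{BS} S. Braun and R. Sauer, \emph{Volume and macroscopic scalar curvature}, Geom. Funct. Anal. 31 (2021), 1321--1376.

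\bibitem{BW} S. Brendle and Y. Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem{CL} O. Chodosh and C. Li, \emph{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. 199 (2024), 707--740.

\bibitem{FIN} M. Feldman, T. Ilmanen and L. Ni, \emph{Entropy and reduced distance for Ricci expanders}, J. Geom. Anal. 15 (2005), 49--62.

\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{Gromov} M. Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.

\bibitem{Guth} L. Guth, \emph{Volumes of balls in large Riemannian manifolds}, Ann. of Math. 173 (2011), 51--76.

\bibitem{HI} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. 59 (2001), 353--437.

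\bibitem{KSX} D. Kazaras, A. Song and K. Xu, \emph{Scalar curvature and volume entropy of hyperbolic 3-manifolds}, preprint, 2023.

\bibitem{KL} B. Kleiner and J. Lott, \emph{Notes on Perelman's papers}, Geom. Topol. 12 (2008), 2587--2855.

\bibitem{LeBrun} C. LeBrun, \emph{Four-manifolds without Einstein metrics}, Math. Res. Lett. 3 (1996), 133--147.

\bibitem{LUY} M. Lesourd, R. Unger and S.-T. Yau, \emph{The positive mass theorem with arbitrary ends}, arXiv:2103.02744.

\bibitem{LW} P. Li and J. Wang, \emph{Complete manifolds with positive spectrum, II}, J. Differential Geom. 62 (2002), 143--162.

\bibitem{List} B. List, \emph{Evolution of an extended Ricci flow system}, Comm. Anal. Geom. 16 (2008), 1007--1048.

\bibitem{Maggi} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge Univ. Press, 2012.

\bibitem{Muller} R. M\"uller, \emph{Ricci flow coupled with harmonic map flow}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), 101--142.

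\bibitem{OpenAI} OpenAI, \emph{Positive scalar curvature and uniform codimension-two width}, preprint, 2026, github.com/openai/math.

\bibitem{Perelman} G. Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.

\bibitem{Schoen89} R. Schoen, \emph{Variational theory for the total scalar curvature functional for Riemannian metrics and related topics}, Lecture Notes in Math. 1365, Springer, 1989, 120--154.

\bibitem{SY79} R. Schoen and S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. 65 (1979), 45--76.

\bibitem{SY81} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. 79 (1981), 231--260.

\bibitem{SY17} R. Schoen and S.-T. Yau, \emph{Positive scalar curvature and minimal hypersurface singularities}, arXiv:1704.05490.

\bibitem{Struwe} M. Struwe, \emph{The existence of surfaces of constant mean curvature with free boundaries}, Acta Math. 160 (1988), 19--64.

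\end{thebibliography}

\end{document}
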